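\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\dt{\partial_t}
\def\kap{\kappa}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\Co{\mathcal{C}}
\def\No{\mathcal{N}}
\def\Qo{\mathcal{Q}}
\def\bp{\mathbf{p}}
\def\bq{\mathbf{q}}
\def\bv{\mathbf{v}}
\def\bd{\mathbf{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title[Inviscid limit over a rotating no-slip wall]{The inviscid limit for rotating Navier--Stokes flows over a no-slip wall on exponentially long times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{35Q30, 76D05, 76D10, 76U05}
\keywords{Navier--Stokes equations, rotating fluids, inviscid limit, boundary layers, dispersion}

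\begin{abstract}
We consider the 3D Navier--Stokes equation with constant rotation in a half space with the no-slip condition. For localized analytic data of size $\epsilon$, not necessarily axisymmetric, we prove that the inviscid limit and the Prandtl expansion hold up to time $\exp(c\epsilon^{-1/5})$. The time scale of the classical analytic theory is $\epsilon^{-1}$. At all later times every Leray--Hopf solution stays exponentially close to a free inertial wave, so any anomalous dissipation is exponentially small in $\epsilon^{-1/5}$. In particular, for such data of any size, a fast enough rotation makes the inviscid limit hold on any prescribed time interval. This carries the dispersive mechanism of Guo, Pausader and Widmayer \cite{GPW} and Ko \cite{Ko} to flows with a nonlinear boundary layer.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

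We study the incompressible Navier--Stokes--Coriolis equation in the half space $\HH=\{x=(x_h,z)\in\R^2\times\R: z>0\}$, with the fluid adhering to the wall:
\begin{equation}\label{eq:full}
\begin{cases}
\dt U-\nu\Delta U+(U\cdot\nabla)U+\delta^{-1}e_3\times U+\nabla P=0,\\
\dv U=0,\qquad U|_{z=0}=0,
\end{cases}
\qquad (t,x)\in\R_+\times\HH .
\end{equation}
Here $\nu$ is the viscosity and $\delta^{-1}$ measures the speed of rotation. In an inertial frame, \eqref{eq:full} is the Navier--Stokes equation for a finite energy perturbation of a rigid rotation, above a plate that turns with the fluid.

Without the wall, the stabilizing effect of rotation is known to survive as $\nu\to0$. Guo, Pausader and Widmayer \cite{GPW} proved that small localized axisymmetric data give global solutions of the Euler--Coriolis equation on $\R^3$, and Ren and Tian \cite{RT} removed the symmetry. Ko \cite{Ko} showed that in the axisymmetric class one smallness threshold works for every viscosity, and deduced the inviscid limit on every bounded time interval.

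A wall changes the nature of the problem. The inviscid flow slips along it, and the viscous flow must develop a thin layer in which the vorticity is unbounded as $\nu\to0$. Whether the inviscid limit holds in this situation is a classical open question, which Kato \cite{Kato} showed to be equivalent to the absence of anomalous dissipation near the wall. Sammartino and Caflisch \cite{SC} proved the limit for analytic data on a short time interval; see also \cite{Mae,WWZ,NN,FTZ,KVW}. Both restrictions reflect real phenomena, since boundary layers can be violently unstable \cite{Gre,GN}, and solutions of the Prandtl equation can blow up \cite{EE,KVWb}. This suggests the following counterpart of the problem treated in \cite{Ko}.

\medskip
\noindent\textbf{Question}: \textit{Does rotation extend the validity of the no-slip inviscid limit beyond the nonlinear time scale? How much energy can be lost at the wall afterwards?}
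\medskip

The goal of this paper is to answer these questions for analytic data. As in \cite{Ko}, we put $u(t,x)=\delta U(\delta t,x)$ and $\kap=\nu\delta$, which gives
\begin{equation}\label{eq:NSC}
\begin{cases}
\dt u-\kap\Delta u+(u\cdot\nabla)u+e_3\times u+\nabla p=0,\\
\dv u=0,\qquad u|_{z=0}=0,\qquad u|_{t=0}=u_0 .
\end{cases}
\end{equation}
The Euler--Coriolis equation is \eqref{eq:NSC} with $\kap=0$ and the boundary condition $u_3|_{z=0}=0$. We call $u_0$ \emph{admissible} if it is the restriction to $\HH$ of a real divergence-free field on $\R^3$ whose horizontal part is even in $z$, whose vertical part is odd in $z$, and for which
\begin{equation}\label{def:Y}
\|u_0\|_Y:=\|e^{2|\xi|}\widehat{u_0}\|_{L^2}+\|e^{2|\xi|}\nabla_\xi\widehat{u_0}\|_{L^2}<\infty .
\end{equation}
The parity is a compatibility condition at the wall. Admissible data are dense in the energy space $L^2_\sigma(\HH)$, and they may or may not vanish at $z=0$. We write $\mathbb P$ for the Leray projector on $\R^3$ and $\Co=-\mathbb P(e_3\times\cdot)$, so that $e^{t\Co}$ is the unitary group of inertial waves.

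\begin{theorem}\label{thm:main}
There exist $\epsilon^*,c>0$ with the following property. Let $u_0$ be admissible with $\|u_0\|_Y\le\epsilon\le\epsilon^*$, and for each $\kap>0$ let $u^\kap$ be any Leray--Hopf solution of \eqref{eq:NSC}. There is a time $T=T(\epsilon)\ge\exp(c\epsilon^{-1/5})$ such that:

\smallskip\noindent
(a) The Euler--Coriolis equation has an analytic solution $u$ on $[0,T]$ with datum $u_0$. For all sufficiently small $\kap$, depending on $\epsilon$, the solution $u^\kap$ is bounded and unique on $[0,T]$, and
\[
\sup_{0\le t\le T}\|u^\kap(t)-u(t)\|_{L^2(\HH)}\le C_\epsilon\,\kap^{1/4}.
\]
Moreover, the Prandtl expansion of $u^\kap$ is valid in $L^\infty([0,T]\times\HH)$.

\smallskip\noindent
(b) With $u_+=e^{-T\Co}u(T)$,
\begin{equation}\label{eq:alltime}
\limsup_{\kap\to0}\ \sup_{t\ge T}\ \|u^\kap(t)-e^{t(\Co+\kap\Delta)}u_+\|_{L^2(\HH)}\le\exp(-c\epsilon^{-1/5}).
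\end{equation}
Consequently, for any times $t_\kap$ with $\kap t_\kap\to0$,
\begin{equation}\label{eq:dissipation}
\limsup_{\kap\to0}\ \kap\int_0^{t_\kap}\|\nabla u^\kap\|^2_{L^2(\HH)}\,dt\le\exp(-c\epsilon^{-1/5}).
\end{equation}
\end{theorem}

See Theorem \ref{thm:precise} for a more detailed statement. In the variables of \eqref{eq:full} one has $\epsilon=\delta\|U_0\|_Y$, so the datum need not be small. For every admissible $U_0\neq0$ and all small $\delta$, the no-slip inviscid limit holds for
\[
0\le t\le\delta\exp\big(c(\delta\|U_0\|_Y)^{-1/5}\big).
\]
Thus a rotation speed that is polylogarithmic in the length of a given time interval prevents separation of the boundary layer on that interval. To the best of our knowledge, this is the first result in which dispersion carries the no-slip inviscid limit, with isotropic viscosity and a nonlinear Prandtl layer, beyond the nonlinear time scale.

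The theorem stops short of a full analogue of \cite{Ko}. After time $T$ we prove neither regularity of $u^\kap$ nor exact convergence, only the exponentially small bound \eqref{eq:alltime}. The viscosity must be very small in terms of $T$, and we do not expect the exponent $1/5$ to be optimal.

\subsection{Quantitative comparison with previous results}

\begin{itemize}
\item The results of \cite{SC,Mae,WWZ,NN,FTZ,KVW} concern the equation without rotation. They reach a time inversely proportional to the size of the data, which is $\epsilon^{-1}$ in the variables of \eqref{eq:NSC}. Longer times are known for special flows, such as plane-parallel or circular ones, whose layers obey linear equations; see the survey \cite{MM}. For the two-dimensional Prandtl equation alone, Ignatova and Vicol \cite{IV} proved almost global existence of small analytic solutions. Theorem \ref{thm:main}(a) obtains a time of this type for the three-dimensional Navier--Stokes equation.

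\item The theory of Ekman layers \cite{GM,Mas,Rou,CDGG} sends the Rossby number to zero together with the viscosity. It requires either a horizontal viscosity much larger than the vertical one, or a bound on the Reynolds number of the layer, which in our variables is $\epsilon\kap^{-1/2}$. Here $\epsilon$ is fixed and this number tends to infinity.

\item Vasseur and Yang \cite{VY} bound the energy of the difference between inviscid limits and the Euler flow, without analyticity, by a quantity that is cubic in the slip velocity. In our setting, \eqref{eq:alltime} and \eqref{eq:dissipation} are smaller than every power of $\epsilon$ and do not deteriorate in time.
\end{itemize}

\subsection{Overview of the techniques and plan of the article}

Near a no-slip wall, the known estimates lose radius of analyticity at a rate proportional to an analytic $L^\infty$ norm of the velocity. If that norm decays like $\epsilon/t$ up to logarithms, the radius lasts for an exponentially long time. There are three steps in making this work.

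First, the decay has to be proved in an analytic norm. It does not follow from \cite{GPW,RT,Ko} by interpolation, because analytic product estimates see both factors at the full radius. We truncate the Euler--Coriolis equation at frequency $K\sim\log T$ and prove decay for the truncated system \emph{with complex data}. Complex translations then give the analytic bounds, and the truncation error is a negative power of $T$. The decay comes from the space-time resonance method \cite{GMS} with a single weight. The main point is a division lemma, Lemma \ref{lem:division}, which gives a short proof in all frequency regimes. It builds on the description of the resonant set in \cite{GPW} and on the null structure found in \cite{RT}.

Second, the layer must decay as well. We compare it pointwise with a positive solution of the heat equation. That solution has a tail of size about $1/t$, which is not integrable. Such a tail is generically present even for a linear layer driven by a rapidly decaying slip, and this is why our method does not give (a) for all time.

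Third, the remainder is estimated in $L^2$, with conormal analyticity. The constants in front of the terms that lose a derivative have to be independent of $T$, and we obtain this by a complex deformation of the Stokes semigroup. The shrinking radius goes back to \cite{SC} and is used here in the time-integrated form of Chemin \cite{Che}. The use of Hardy's inequality to trade the shear of the layer for one horizontal derivative in an $L^2$ estimate is as in \cite{CMSZ}.

For part (b) we discard the layer altogether. At time $T$ the flow is close in $L^2$ to a wave whose frequencies avoid the degenerate directions. Such a wave has already left the wall, and its Lipschitz norm is integrable in time, so a relative energy argument in the style of \cite{Kato} applies.

Section \ref{sec:prelim} fixes the notation, and Section \ref{sec:precise} states the result in detail. Section \ref{sec:linear} contains the linear estimates and Section \ref{sec:bilinear} the bilinear ones. The inviscid flow is constructed in Section \ref{sec:B}, and the layer and the remainder in Section \ref{sec:X}. Late times are treated in Section \ref{sec:late}.

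\section{Preliminaries}\label{sec:prelim}

Throughout the paper
\begin{equation}\label{def:parameters}
L=c_0\epsilon^{-1/5},\qquad T=e^L,\qquad K=100L ,
\end{equation}
where $c_0$ is a small absolute constant and $\epsilon^*$ is chosen afterwards, so that $L$ is large. Thus $\epsilon L^5=c_0^5$ is small. Constants implicit in $\lesssim$ are independent of $\epsilon$, $T$ and $\kap$. Constants denoted by $C_T$ may depend on $T$, but not on $\kap$.

\subsection{Dispersive unknowns}
The dispersion relation is $\Lambda(\xi)=\xi_3/|\xi|$. We use the helical decomposition, as in \cite{Wal,RT}. For $\xi\ne0$ and a sign $\sigma$, put
\[
\lambda=\sigma|\xi|,\qquad n=\xi/\lambda,\qquad \omega=e_3\cdot n=\sigma\Lambda(\xi),
\]
and let $\Pi_\sigma(\xi)$ be the orthogonal projection of $\mathbb C^3$ onto $\{a: i\,n\times a=a\}$. Then $\Pi_++\Pi_-$ is the symbol of $\mathbb P$, and $\sum_\sigma i\sigma\Lambda\Pi_\sigma$ is the symbol of $\Co$ on divergence-free fields. The Euler--Coriolis equation on $\R^3$ reads
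\begin{equation}\label{eq:Euler}
\dt u=\Co u+\No(u,u),\qquad \No(a,b)=-\tfrac12\mathbb P(a\cdot\nabla b+b\cdot\nabla a).
\end{equation}
Let $\xi_1=\xi-\eta$ and $\xi_2=\eta$ be the input frequencies, with signs $\sigma_j$ and corresponding $\lambda_j,n_j,\omega_j$. For $a_j$ in the range of $\Pi_{\sigma_j}(\xi_j)$ we have $i\xi_j\times a_j=\lambda_ja_j$. Hence the symbol of $\Pi_\sigma\No$ is a constant multiple of
\begin{equation}\label{def:m}
\mathfrak m[a_1,a_2]=-i\,\Pi_\sigma(\xi)\big((a_1\cdot\xi_2)a_2+(a_2\cdot\xi_1)a_1\big)=(\lambda_2-\lambda_1)\,\Pi_\sigma(\xi)(a_1\times a_2).
\end{equation}
We extend $\mathfrak m$ to all vectors by composing it with the projections $\Pi_{\sigma_j}(\xi_j)$. For a bilinear symbol $\mathfrak a$ we write
\[
\Qo_{\mathfrak a}(g_1,g_2)(t)=\mathcal F^{-1}\int_{\R^3}e^{it\Phi}\,\mathfrak a[\widehat{g_1}(\xi_1),\widehat{g_2}(\xi_2)]\,d\eta,\qquad \Phi=\omega_1+\omega_2-\omega .
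\]

\subsection{Vector fields}\label{sec:fields}
We use three families $D=(\partial_1,\partial_2,D_3)$ of commuting vector fields:
\[
D_3=\partial_z\ \text{ on }\R^3,\qquad D_3=y\partial_y\ \text{ in the layer variable }y=z/\sqrt\kap,\qquad D_3=\phi\,\partial_z\ \text{ on }\HH,
\]
where $\phi(z)=1-e^{-z}$. Given a norm $|\cdot|_E$, define
\[
\|g\|_{E;r,s}=\sum_{\alpha\in\mathbb N^3}(1+|\alpha|)^s\frac{r^{|\alpha|}}{\alpha!}|D^\alpha g|_E .
\]
All radii $r$ below lie between two positive absolute constants. Directly from the definition,
\begin{equation}\label{eq:derivative}
\|D_jg\|_{E;r,s}\lesssim\|g\|_{E;r,s+1},\qquad \|g\|_{E;r/2,s}\lesssim_s\|g\|_{E;r,0}.
\end{equation}
If $|gg'|_E\le|g|_{E_1}|g'|_{E_2}$ and $|gg'|_E\le|g|_{E_3}|g'|_{E_4}$, the Leibniz rule gives
\begin{equation}\label{eq:product}
\|gg'\|_{E;r,s}\lesssim_s\|g\|_{E_1;r,s}\|g'\|_{E_2;r,0}+\|g\|_{E_3;r,0}\|g'\|_{E_4;r,s}.
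\end{equation}
The flow of $\phi\,\partial_z$ and its derivative are
\begin{equation}\label{def:flow}
\Psi_\theta(z)=z+\log\big(1+(e^\theta-1)\phi(z)\big),\qquad J_\theta=\partial_z\Psi_\theta=\frac{e^\theta}{1+(e^\theta-1)\phi}.
\end{equation}
Both are holomorphic in $\theta$ near $0$, uniformly in $z\ge0$. For a vector field $a$ on $\HH$ we put $a^\sharp=(a_1,a_2,a_3/\phi)$, so that $a\cdot\nabla=a^\sharp\cdot D$.

\subsection{Localizations}\label{sec:local}
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $k\in2^{\mathbb Z}$ let $\psi_k(\xi)=\chi(|\xi|/k)-\chi(2|\xi|/k)$. Let $\widetilde P_k$ be a smooth projection to $|\xi|\sim k$ whose symbol equals $1$ on the support of $\psi_k$. We localize bilinear terms by
\[
\chi_*=\chi(|\xi|/K)\,\psi_k(\xi)\,\psi_{k_1}(\xi_1)\,\psi_{k_2}(\xi_2).
\]
By the symmetry of $\No$ we always assume $k_2\le k_1$. Put $k_{\min}=\min\{k,k_2\}$ and $\mu=k_{\min}/k_1$. If $\chi_*\not\equiv0$, then $k_1/8\le\max\{k,k_2\}\le8k_1$. There are two configurations, each with its own coordinates:
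\begin{align*}
\text{(I)}\quad &k_2\le k: &(\bp,\bq)&=(\eta/k_2,\ \xi/k_1), & \xi_1&=k_1(\bq-\mu\bp),\\
\text{(II)}\quad &k<k_2: &(\bp,\bq)&=(\xi/k,\ \eta/k_1), & \xi_1&=k_1(\mu\bp-\bq).
\end{align*}
On the support of $\chi_*$, the point $(\bp,\bq,\mu)$ lies in the compact set
\[
\mathcal K=\{\tfrac12\le|\bp|\le2,\ \ \tfrac1{16}\le|\bq|\le16,\ \ 0\le\mu\le1,\ \ |\bq-\mu\bp|\ge\tfrac12\}.
\]
A symbol is called \emph{regular} if it is supported in the support of $\chi_*$ and each of its derivatives in $(\bp,\bq)$ is bounded uniformly in the parameters. The symbol $k_1^{-1}\chi_*\mathfrak m$ is regular. The class is stable under $k\nabla_\xi$ and $k_2\nabla_\eta$, and under multiplication by $k\nabla_\xi\Phi$. The Fourier transform of a regular symbol $\mathfrak a$ in $(\bp,\bq)$ is bounded in $L^1$, so H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|\Qo_{\mathfrak a}(g_1,g_2)(t)\|_{L^2}\lesssim\|e^{i\sigma_jt\Lambda}\widetilde P_{k_j}g_j\|_{L^\infty}\|\widetilde P_{k_l}g_l\|_{L^2},\qquad\{j,l\}=\{1,2\}.
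\end{equation}
By the Cauchy--Schwarz inequality we also have the set size estimate
\begin{equation}\label{eq:setsize}
\|\Qo_{\mathfrak a}(g_1,g_2)(t)\|_{L^2}\lesssim k_{\min}^{3/2}\|\widetilde P_{k_1}g_1\|_{L^2}\|\widetilde P_{k_2}g_2\|_{L^2}.
\end{equation}

\section{Precise main theorem}\label{sec:precise}

Two norms are used. The first measures the localization of a profile on $\R^3$:
\[
\|g\|_B=\|\widehat g\|_{L^2}+\big\||\xi|\nabla_\xi\widehat g\big\|_{L^2}.
\]
The second records the loss of analyticity. Given an initial radius $r$, put
\begin{equation}\label{def:rho}
\rho(t)=r\Big(1-\frac{\log(1+t)}{4L}\Big)\in[r/2,r],\qquad|\rho'(t)|\sim\frac1{L(1+t)},\qquad0\le t\le T.
\end{equation}
For a family of norms $E=E(t)$ and $\gamma\ge0$, define
\[
\|w\|_{X^s}=\sup_{0<t\le T}e^{-\gamma t}\|w\|_{E;\rho(t),s}+\int_0^Te^{-\gamma t}\big(|\rho'|\,\|w\|_{E;\rho(t),s+1}+\gamma\|w\|_{E;\rho(t),s}\big)\,dt .
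\]

Let $u$ be the inviscid flow and $\bar u=u_h|_{z=0}$ its slip velocity. The boundary layer is described by a profile $v(t,x_h,y)\in\R^2$ that solves the Prandtl equation with Coriolis force,
\begin{equation}\label{eq:Prandtl}
\begin{gathered}
\dt v-\partial_y^2v+v^\perp=F,\qquad v|_{y=0}=-\bar u,\qquad v|_{y=\infty}=0,\qquad v|_{t=0}=0,\\
F=-(\bar u+v)\cdot\nabla_hv-v\cdot\nabla_h\bar u+(\dv_h\bar u+\mathcal M\dv_hv)\,y\partial_yv .
\end{gathered}
\end{equation}
Here $v^\perp=(-v_2,v_1)$ and $\mathcal Mg(y)=\int_0^1g(\tau y)\,d\tau$. We write $v^\kap(t,x)=(v(t,x_h,z/\sqrt\kap),0)$.

\begin{theorem}\label{thm:precise}
There are $c_0,c_1,\epsilon^*\in(0,1)$ such that the following holds. Let $u_0$ be admissible with $\|u_0\|_Y\le\epsilon\le\epsilon^*$, and let $T$ be given by \eqref{def:parameters}. Then \eqref{eq:Euler} and \eqref{eq:Prandtl} have solutions $u$ and $v$ on $[0,T]$, with the bounds \eqref{eq:Eulerbound} and \eqref{eq:layerbound} below. There is $\kap_0(T)>0$ such that for $0<\kap\le\kap_0(T)$, every Leray--Hopf solution $u^\kap$ of \eqref{eq:NSC} satisfies
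\begin{gather}
\|u^\kap-u-v^\kap\|_{L^2(\HH)}\le C_T\kap^{1/2},\qquad\|u^\kap-u-v^\kap\|_{L^\infty(\HH)}\le C_T\kap^{1/4},\qquad0\le t\le T,\label{eq:expansion}\\
\|u^\kap(t)-e^{t(\Co+\kap\Delta)}u_+\|_{L^2(\HH)}\le T^{-c_1},\qquad t\ge T.\label{eq:late}
\end{gather}
\end{theorem}

The only information about the inviscid flow that we need is the following.

\begin{proposition}\label{prop:Euler}
Under the assumptions of Theorem \ref{thm:precise}, \eqref{eq:Euler} has a real solution $u$ on $[0,T]\times\R^3$ with datum $u_0$ and the same parity, such that for every $s$
\begin{equation}\label{eq:Eulerbound}
\|u(t)\|_{L^2;\frac1{16},s}+\|\dt u(t)\|_{L^2;\frac1{16},s}\lesssim_s\epsilon,\qquad\|u(t)\|_{L^\infty;\frac1{16},s}\lesssim_s\frac{\epsilon L^2}{1+t}.
\end{equation}
Moreover, there is a real divergence-free $g$, with $\widehat g$ supported in $\{|\xi|\le2K\}$, such that
\begin{equation}\label{eq:g}
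\|u_+-g\|_{L^2}\lesssim T^{-9},\qquad\|g\|_B\lesssim1,\qquad\|\chi(|\nabla|/k)g\|_{L^2}\lesssim k\quad\text{for all }k>0.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:precise}]
Take $c=c_0c_1$. We have $\|v^\kap\|_{L^2(\HH)}=\kap^{1/4}\|v\|_{L^2}\le C_T\kap^{1/4}$, so \eqref{eq:expansion} gives the convergence in (a). It also shows that the rate is exact whenever $\bar u(t)\neq0$, and that $u^\kap$ is bounded on $[0,T]$. A bounded solution is unique among Leray--Hopf solutions. The bound \eqref{eq:alltime} follows from \eqref{eq:late}.

For \eqref{eq:dissipation} we may assume $t_\kap\ge T$. The flows $e^{t\Co}$ and \eqref{eq:Euler} conserve energy and parity, and $\kap t_\kap\to0$. Hence $\|e^{t_\kap(\Co+\kap\Delta)}u_+\|_{L^2(\HH)}\to\|u_0\|_{L^2(\HH)}$. By \eqref{eq:late} and the energy inequality,
\[
2\kap\int_0^{t_\kap}\|\nabla u^\kap\|_{L^2}^2\,dt\le\|u_0\|^2_{L^2(\HH)}-\|u^\kap(t_\kap)\|^2_{L^2(\HH)}\le2\|u_0\|_{L^2(\HH)}T^{-c_1}+o(1).\qedhere
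\]
\end{proof}

We will solve three equations of the form $w=w_0+\ell(w)+q(w,w)$ in a Banach space, with $\ell$ linear and $q$ bilinear. If $\|\ell\|\le\frac12$ and $\|q\|\,\|w_0\|\le\frac1{32}$, the contraction principle gives a solution with $\|w\|\le4\|w_0\|$.

\section{Dispersive decay and semigroup estimates}\label{sec:linear}

\begin{proposition}\label{prop:decay}
For $t\ge0$,
\[
\|e^{\pm it\Lambda}\widetilde P_kg\|_{L^\infty}\lesssim k^{3/2}\,\frac{\log^{1/2}(2+t)}{1+t}\,\|g\|_B .
\]
\end{proposition}

\begin{proof}
By scaling we may take $k=1$, and by Bernstein's inequality $t\ge2$. The localized Fourier transform is then bounded in $H^1(\R^3)$ by $\|g\|_B$. Split it smoothly into pieces supported in $\{|\xi_h|\le|\xi|/2\}$ and in $\{|\xi_h|\ge|\xi|/4\}$. Foliate the first region by horizontal planes and the second by meridional half planes. The Hessian determinants of $\Lambda$ on these slices are, respectively,
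\[
\frac{\xi_3^2(|\xi|^2-3|\xi_h|^2)}{|\xi|^8}\qquad\text{and}\qquad-\frac{|\xi_h|^2}{|\xi|^6}.
\]
They are bounded away from zero on the corresponding supports, and $x\cdot\xi$ is affine on each slice.

Fix a slice, with coordinate $\zeta\in\R^2$, and let $a$ be the amplitude on it. Let $\psi$ be a smooth cutoff equal to $1$ on the support, and put $I(x')=\int e^{i(\pm t\Lambda+x'\cdot\zeta)}\psi\,d\zeta$. Stationary phase gives $\|I\|_{L^\infty}\lesssim t^{-1}$ and Plancherel's theorem gives $\|I\|_{L^2}\lesssim1$, uniformly in the slice. Therefore
\[
\Big|\int e^{i(\pm t\Lambda+x'\cdot\zeta)}a\,d\zeta\Big|\lesssim t^{-1}\int_{|w|\le t}|\widehat a(w)|\,dw+\|\widehat a\|_{L^2(|w|\ge t)}\lesssim t^{-1}\log^{1/2}(2+t)\,\|a\|_{H^1}.
\]
Integrating over the slices and using the Cauchy--Schwarz inequality completes the proof.
\end{proof}

The next lemma turns the decrease of the radius into a gain of one derivative.

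\begin{lemma}\label{lem:CK}
Let $\rho(0)=r$. Suppose that for all $\alpha$ and $0<t\le T$,
\begin{equation}\label{eq:majorant}
\frac{|D^\alpha w(t)|_{E(t)}}{\alpha!}\lesssim\int_0^t\sum_{j=0}^{\alpha_3}(2r)^{-j}\,\frac{|D^{\alpha-je_3}F(\tau)|_{E(\tau)}}{(\alpha-je_3)!}\,d\tau .
\end{equation}
Then $\|w\|_{X^s}\lesssim_s\int_0^Te^{-\gamma t}\|F\|_{E;\rho(t),s}\,dt$, uniformly in $\gamma\geq 0$.
\end{lemma}

\begin{proof}
Let $g_\alpha(\tau)$ be the sum in \eqref{eq:majorant}. Since $\rho\le r$,
\[
\sum_\alpha(1+|\alpha|)^s\rho^{|\alpha|}g_\alpha\le\Big(\sum_j(1+j)^s2^{-j}\Big)\|F\|_{E;\rho,s}.
\]
The function $m_\alpha=e^{-\gamma t}\rho^{|\alpha|+1}$ is decreasing, so
\[
\sup_tm_\alpha(t)\int_0^tg_\alpha\,d\tau+\int_0^T|m_\alpha'(t)|\int_0^tg_\alpha\,d\tau\,dt\le2\int_0^Tm_\alpha g_\alpha\,d\tau .
\]
We have $|m'_\alpha|=e^{-\gamma t}\rho^{|\alpha|}(\gamma\rho+(1+|\alpha|)|\rho'|)$ and $\rho\sim1$. Multiply by $(1+|\alpha|)^s$ and sum over $\alpha$.
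\end{proof}

We now verify \eqref{eq:majorant} for the heat and Stokes semigroups. Let $H(t)$ be the Dirichlet heat semigroup on $\{y>0\}$, and put
\[
h_d(t,y)=\frac{y\,e^{-y^2/(4dt)}}{\sqrt{4\pi dt^3}}\quad(d=1,2),\qquad G(t,y)=\int_0^th_2(t-\tau,y)\,\frac{d\tau}{1+\tau}.
\]

\begin{lemma}\label{lem:heat}
For $0<\tau\le t\le T$,
\begin{equation}\label{eq:G}
G(t,y)\lesssim\frac L{1+t},\qquad G(t,y)\le C_Te^{-y},\qquad H(2(t-\tau))G(\tau)\le G(t).
\end{equation}
With $D_3=y\partial_y$, and for $F$ with values in a Banach space and all $D_3^jF$ bounded, we have pointwise in $y$
\begin{equation}\label{eq:heatmajorant}
\frac{|D_3^jh_1|}{j!}\lesssim10^jh_2,\qquad\frac{|D_3^nH(t)F|}{n!}\lesssim\sum_{j=0}^n10^j\,\frac{H(2t)|D_3^{n-j}F|}{(n-j)!}.
\end{equation}
\end{lemma}

\begin{proof}
For the first bound in \eqref{eq:G}, use $h_2(t,y)\lesssim1/t$ on $\tau\le t/2$ and $\int_0^\infty h_2\,dt=1$ on $\tau\ge t/2$. The second follows from $G\le\operatorname{erfc}(y/\sqrt{8T})$. The third follows from $H(2(t-\tau))h_2(\tau-\tau')=h_2(t-\tau')$.

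For complex $|\theta|\le\frac1{10}$ we have $\operatorname{Re}e^{2\theta}\ge\frac12$, and hence $|h_1(t,e^\theta y)|\lesssim h_2(t,y)$. The kernel of $H(t)$ is
\[
(4\pi t)^{-1/2}e^{-(y-y')^2/(4t)}(1-e^{-yy'/t}),
\]
so the modulus of the kernel of $H(te^{-2\theta})$ is at most a constant times the kernel of $H(2t)$. For real $\theta$ we have $(H(t)F)(e^\theta y)=\big(H(te^{-2\theta})[F(e^\theta\cdot)]\big)(y)$. Differentiating at $\theta=0$ and applying Cauchy's estimates to the kernels gives \eqref{eq:heatmajorant}.
\end{proof}

Let $A$ be the Stokes operator on $L^2_\sigma(\HH)$ with the no-slip condition, $\mathbb P_\HH$ the Leray projector on $\HH$, and $S(\tau)=e^{-\tau A}\mathbb P_\HH$.

\begin{lemma}\label{lem:Stokes}
Let $D_3=\phi\,\partial_z$. There is an absolute constant $\theta_0>0$ such that for $0<\tau\le1$,
\[
\frac{\|D^\alpha S(\tau)F\|_{L^2}+\sqrt\tau\,\|\nabla D^\alpha S(\tau)F\|_{L^2}}{\alpha!}\lesssim\sum_{j=0}^{\alpha_3}\theta_0^{-j}\,\frac{\|D^{\alpha-je_3}F\|_{L^2}}{(\alpha-je_3)!}.
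\]
\end{lemma}

\begin{proof}
For real $\theta$ let $C_\theta g=g(x_h,\Psi_\theta(z))$. This is a strongly continuous group on $L^2(\HH)$ with generator $D_3$. Put $\Theta=\operatorname{diag}(J_\theta,J_\theta,1)$. Since $\dv(\Theta C_\theta g)=J_\theta C_\theta\dv g$, the map $\Theta C_\theta$ is an isomorphism of the complex space $\mathcal V=\{g\in H^1_0:\dv g=0\}$.

Let $|\lambda|\ge1$ and $|\arg\lambda|\le3\pi/4$. Changing variables in the weak form of the resolvent equation, we see that $w=\Theta C_\theta(\lambda+A)^{-1}\mathbb P_\HH C_\theta^{-1}F$ is the element of $\mathcal V$ for which
\begin{equation}\label{eq:form}
\int_\HH\big(\lambda\,\Theta^{-1}w\cdot\Theta^{-1}\overline g+\nabla_\theta(\Theta^{-1}w):\nabla_\theta(\Theta^{-1}\overline g)\big)J_\theta\,dx=\int_\HH F\cdot\Theta^{-1}\overline g\,J_\theta\,dx
\end{equation}
for all $g\in\mathcal V$, where $\nabla_\theta=(\nabla_h,J_\theta^{-1}\partial_z)$. The coefficients of \eqref{eq:form} are holomorphic in $\theta$, and $|J_\theta-1|+|\partial_zJ_\theta|\lesssim|\theta|$ by \eqref{def:flow}.

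Equip $\mathcal V$ with the norm $(|\lambda|\|w\|_{L^2}^2+\|\nabla w\|_{L^2}^2)^{1/2}$. At $\theta=0$ the modulus of the left side of \eqref{eq:form} with $g=w$ dominates the square of this norm, uniformly in $\lambda$. For complex $\theta$ the form changes by $O(|\theta|)$ in this norm. By the Lax--Milgram lemma, \eqref{eq:form} has a unique solution for $|\theta|<2\theta_0$. It is holomorphic in $\theta$ and satisfies $|\lambda|\|w\|_{L^2}+|\lambda|^{1/2}\|\nabla w\|_{L^2}\lesssim\|F\|_{L^2}$.

Now integrate $(2\pi i)^{-1}e^{\lambda\tau}\Theta^{-1}w$ over the boundary of $\{|\lambda|\ge1/\tau,\ |\arg\lambda|\le3\pi/4\}$. This extends $S_\theta=C_\theta S(\tau)C_\theta^{-1}$ holomorphically to $|\theta|<2\theta_0$, with
\[
\|S_\theta F\|_{L^2}+\sqrt\tau\,\|\nabla S_\theta F\|_{L^2}\lesssim\|F\|_{L^2}.
\]
Differentiate $C_\theta S(\tau)F=S_\theta C_\theta F$ at $\theta=0$ and use Cauchy's estimates. Horizontal derivatives commute with all of these operators, and the lemma follows.
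\end{proof}

\section{Bounds on bilinear terms}\label{sec:bilinear}

When the derivative in the $B$-norm falls on $e^{it\Phi}$, it produces a factor $t\nabla_\xi\Phi$. We remove the factor $t$ by integrating by parts in $\eta$ or in time. This is possible because $\mathfrak m\nabla_\xi\Phi$ can be divided by the pair $(\Phi,\nabla_\eta\Phi)$ with regular quotients.

\subsection{Geometry of vectors}
The gradient of $\omega=\sigma\Lambda(\xi)$ is $\bv=(e_3-\omega n)/\lambda$. It is orthogonal to $n$ and vanishes only when $n=\pm e_3$. We have $\nabla_\eta\Phi=\bv_2-\bv_1$ and $\nabla_\xi\Phi=\bv_1-\bv$. Put $c_{12}=n_1\cdot n_2$. Direct computation, with $\lambda\omega=\lambda_1\omega_1+\lambda_2\omega_2$ for the last line, gives
\begin{align}
\lambda_2n_1\cdot\nabla_\eta\Phi&=\omega_1-c_{12}\omega_2,\qquad-\lambda_1n_2\cdot\nabla_\eta\Phi=\omega_2-c_{12}\omega_1,\label{id:a}\\
(\lambda_2n_1-\lambda_1n_2)\cdot\nabla_\eta\Phi&=(1-c_{12})(\omega_1+\omega_2),\label{id:b}\\
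\lambda_1\lambda_2\,\partial_{\eta_3}\Phi&=(1-\omega_2^2)(\lambda_1-\lambda_2)+\lambda_2(\omega_1-\omega_2)(\omega_1+\omega_2),\label{id:c}\\
\lambda\Phi&=\omega_2(\lambda_1-\lambda_2)+(\lambda-\lambda_1)(\omega_1+\omega_2).\label{id:d}
\end{align}

\begin{lemma}\label{lem:division}
For each choice of signs and each $j\in\{1,2,3\}$, there are regular symbols $\mathfrak a=(\mathfrak a_1,\mathfrak a_2,\mathfrak a_3)$ and $\mathfrak b$ such that
\[
\chi_*\mathfrak m\;k\partial_{\xi_j}\Phi=k_1\big(\mathfrak a\cdot k_2\nabla_\eta\Phi+\mathfrak b\,\Phi\big).
\]
\end{lemma}

\begin{proof}
By homogeneity take $k_1=1$. Put $(\bd,\mathbf e)=(\mu\nabla_\eta\Phi,\nabla_\xi\Phi)$ in configuration (I), and $(\bd,\mathbf e)=(\nabla_\eta\Phi,\mu\nabla_\xi\Phi)$ in configuration (II). Up to factors comparable to $1$, these are $k_2\nabla_\eta\Phi$ and $k\nabla_\xi\Phi$. The functions $\Phi,\bd,\mathbf e,\mathfrak m$ of $(\bp,\bq,\mu)$ are smooth near $\mathcal K$, up to and including $\mu=0$.

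Fix a point of $\mathcal K$, and let $\mathcal I$ be the ideal generated by $\Phi$ and the components of $\bd$ among the germs of smooth functions at that point. We claim that the entries of $\mathfrak m\,\mathbf e$ belong to $\mathcal I$. A finite partition of unity on $\mathcal K$ and multiplication by $\chi_*$ then give the lemma. The claim is trivial unless $\Phi=0$ and $\bd=0$ at the point, which we assume from now on. By \eqref{def:m}, it holds whenever $\lambda_1-\lambda_2\in\mathcal I$.

\smallskip\noindent\textbf{1. The case $\mu>0$.}
If $|c_{12}|<1$, then \eqref{id:a} gives $\omega_1=\omega_2=0$. If $|c_{12}|=1$, the three frequencies are collinear and $\Phi$ is an odd multiple of $\omega_1=\pm\omega_2$, so again $\omega_1=\omega_2=0$. By \eqref{id:c}, $\lambda_1=\lambda_2$ at the point.

If $c_{12}\ne1$, then $\omega_1+\omega_2\in\mathcal I$ by \eqref{id:b}, and so $\lambda_1-\lambda_2\in\mathcal I$ by \eqref{id:c}. If $c_{12}=1$, then $\xi_1=\xi_2$ and $|\lambda|=2|\lambda_1|$. In this case \eqref{id:c} and \eqref{id:d} form a linear system for $(\lambda_1-\lambda_2,\omega_1+\omega_2)$ whose matrix at the point is $\operatorname{diag}(1,\lambda-\lambda_1)$. It is invertible, and again $\lambda_1-\lambda_2\in\mathcal I$.

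\smallskip\noindent\textbf{2. Configuration (I) with $\mu=0$.}
On $\{\mu=0\}$ we have $\xi_2=0$ and $\xi_1=\xi$. There $\mathbf e=0$ if $\sigma=\sigma_1$, while $\mathfrak m=0$ if $\sigma\ne\sigma_1$, by the first formula in \eqref{def:m}. So $\mathfrak m\,\mathbf e$ is a smooth multiple of $\mu$, and it suffices to show that $\mu\in\mathcal I$.

At the point, $\bd=(e_3-\omega_2n_2)/(\sigma_2|\bp|)=0$. Hence $|\omega_2|=1$ and $c_{12}=\omega_1\omega_2$. Since $\omega=\pm\omega_1$, the equation $\Phi=0$ forces $|\omega_1|=\frac12$. By \eqref{id:a},
\[
-\lambda_1n_2\cdot\bd=\mu\,(\omega_2-c_{12}\omega_1),
\]
and the last factor equals $\frac34\omega_2\ne0$ at the point. Thus $\mu\in\mathcal I$.

\smallskip\noindent\textbf{3. Configuration (II) with $\mu=0$.}
Here $\xi_1=-\xi_2$. If $\sigma_1\ne\sigma_2$, then $n_1=n_2$ and $\bd=2\bv_2$. So $\bd=0$ would give $\omega_1=\omega_2=\pm1$ and $|\Phi|\ge1$, which is excluded. Hence $\sigma_1=\sigma_2$ and $c_{12}=-1$. If $|\omega_2|<1$, then \eqref{id:b} and \eqref{id:c} give $\lambda_1-\lambda_2\in\mathcal I$.

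If $|\omega_2|=1$, then $\bq$ is vertical, and $\Phi=-\omega=0$ shows that $\bp$ is horizontal. Since $\nabla\Lambda$ is even,
\[
\bd=\sigma_1\big(\nabla\Lambda(\bq)-\nabla\Lambda(\bq-\mu\bp)\big)=\mu\,\sigma_1\int_0^1\nabla^2\Lambda(\bq-\tau\mu\bp)\,\bp\,d\tau .
\]
At the point the integral equals $-\bq_3|\bq|^{-3}\bp\ne0$, so $\mu\in\mathcal I$. Finally, $\lambda_1-\lambda_2=\sigma_1(|\bq-\mu\bp|-|\bq|)$ is a smooth multiple of $\mu$.
\end{proof}

\subsection{Integration by parts and normal form}

\begin{lemma}\label{lem:bilinear}
Let $t\le T$ and $k_1\lesssim K$. Suppose that $f\in C^1([0,t];L^2)$ satisfies
\[
\|f(\tau)\|_B\le M,\qquad\|\partial_\tau f(\tau)\|_{L^2}\lesssim\frac{L^3M^2}{1+\tau},\qquad0\le\tau\le t .
\]
Then
\[
\Big\|\int_0^t\Qo_{\chi_*\mathfrak m}(f,f)(\tau)\,d\tau\Big\|_B\lesssim k_1(L^3M^2+L^6M^3).
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:decay} and $K\sim L$,
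\begin{equation}\label{eq:piece}
\|e^{\pm i\tau\Lambda}\widetilde P_{k_j}f(\tau)\|_{L^\infty}\lesssim\frac{L^2M}{1+\tau},\qquad j=1,2.
\end{equation}
Call a term \emph{harmless} if it has the form $k_1\int_0^t\Qo_{\mathfrak c}(g_1,g_2)\,d\tau$, where $\mathfrak c$ is regular, one input is $f$, and the other input $g_l$ satisfies $\widehat{g_l}=\widehat f$ or $\widehat{g_l}=k_l\partial\widehat f$. By \eqref{eq:holder} and \eqref{eq:piece}, a harmless term is $O(k_1L^3M^2)$ in $L^2$.

The integral in the statement is harmless. Apply $k\partial_{\xi_j}$ to its Fourier transform. Since $k\lesssim k_1$, we get harmless terms when the derivative falls on $\chi_*\mathfrak m$ or on $\widehat f(\xi-\eta)$. When it falls on the exponential, Lemma \ref{lem:division} gives
\[
i\tau\,k\partial_{\xi_j}\Phi\;\chi_*\mathfrak m\,e^{i\tau\Phi}=k_1\,\mathfrak a\cdot k_2\nabla_\eta e^{i\tau\Phi}+k_1\mathfrak b\,\tau\partial_\tau e^{i\tau\Phi}.
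\]
Integrating the first part by parts in $\eta$ produces harmless terms, because $k_2\le k_1$. Integrating the second part by parts in $\tau$ produces $k_1$ times
\[
t\,\Qo_{\mathfrak b}(f,f)(t)-\int_0^t\Qo_{\mathfrak b}(f,f)\,d\tau-\int_0^t\tau\big(\Qo_{\mathfrak b}(\partial_\tau f,f)+\Qo_{\mathfrak b}(f,\partial_\tau f)\big)\,d\tau .
\]
By \eqref{eq:holder} and \eqref{eq:piece}, these terms are $O(L^2M^2)$, $O(L^3M^2)$ and $O(L^6M^3)$ in $L^2$.
\end{proof}

\section{\texorpdfstring{$B$}{B}-norm bounds}\label{sec:B}

In this section we prove Proposition \ref{prop:Euler}. Let $\chi_K=\chi(|\nabla|/K)$, and consider the truncated system
\begin{equation}\label{eq:truncated}
\dt u^K=\Co u^K+\chi_K\No(u^K,u^K),\qquad u^K(0)=\chi_Kg_0 .
\end{equation}
We regard $\No$ as complex bilinear. Conservation of energy is not used in the next lemma.

\begin{lemma}\label{lem:truncated}
Let $g_0$ be a complex divergence-free field with $\|g_0\|_B\le\epsilon_1$, where $\epsilon_1L^5$ is sufficiently small. Then \eqref{eq:truncated} has a unique solution on $[0,T]$, and its profile $f=e^{-t\Co}u^K$ satisfies
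\[
\|f(t)\|_B\lesssim\epsilon_1,\qquad\|u^K(t)\|_{L^\infty}\lesssim\frac{\epsilon_1L^2}{1+t}.
\]
\end{lemma}

\begin{proof}
Up to constants, $\dt f$ is the sum of the terms $\Qo_{\chi_*\mathfrak m}(f,f)$ over all signs and all $k,k_1,k_2$ with $k_1\lesssim K$. By \eqref{eq:setsize},
\begin{equation}\label{eq:crude}
\|\Qo_{\chi_*\mathfrak m}(g_1,g_2)(t)\|_B\lesssim(1+t)\,k_1k_{\min}^{3/2}\|g_1\|_B\|g_2\|_B .
\end{equation}
This is summable. So the equation for $f$ is an ordinary differential equation in the Banach space of fields with finite $B$-norm and frequencies in $\{|\xi|\le2K\}$. It has a unique solution as long as $M(t)=\sup_{\tau\le t}\|f(\tau)\|_B$ stays finite.

Summing Proposition \ref{prop:decay} over $k\lesssim K$ gives $\|u^K(\tau)\|_{L^\infty}\lesssim L^2M/(1+\tau)$. Writing $\No$ in divergence form, we deduce
\[
\|\partial_\tau f\|_{L^2}\lesssim K\|u^K\|_{L^\infty}\|u^K\|_{L^2}\lesssim\frac{L^3M^2}{1+\tau}.
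\]
By \eqref{eq:crude}, the terms with $k_{\min}\le T^{-2}$ contribute $O(KT^{-1}M^2)$ to $\|f(t)\|_B$. For each $k_1$ there are $O(L)$ remaining pairs $(k,k_2)$, and the sum of the dyadic numbers $k_1\lesssim K$ is $O(L)$. Lemma \ref{lem:bilinear} therefore gives
\[
M\lesssim\epsilon_1+L^5M^2+L^8M^3 ,
\]
and a continuity argument yields $M(T)\lesssim\epsilon_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Euler}]
Here $D=\nabla$. Let $u^K$ solve \eqref{eq:truncated} with $g_0=u_0$. For $a\in\R^3$ with $|a|\le1$, the complex translate $u^K(t,\cdot+ia)$ has Fourier transform $e^{-a\cdot\xi}\widehat{u^K}$. It solves \eqref{eq:truncated} with $g_0=u_0(\cdot+ia)$, and $\|u_0(\cdot+ia)\|_B\lesssim\epsilon$ by \eqref{def:Y}. If $c_0$ is small, Lemma \ref{lem:truncated} applies to all of these translates. Cauchy's estimates on polydiscs of radius $\frac12$, on which $|a|\le\frac{\sqrt3}2$, give
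\begin{equation}\label{eq:uK}
\|u^K\|_{L^2;\frac14,s}\lesssim_s\epsilon,\qquad\|u^K\|_{L^\infty;\frac14,s}\lesssim_s\frac{\epsilon L^2}{1+t}.
\end{equation}

We also have $\|e^{-a\cdot\xi}\mathcal F\No(u^K,u^K)\|_{L^2}\lesssim\epsilon^2L^3\lesssim\epsilon$. Using finitely many unit vectors $a$, we can replace the weight by $e^{0.99|\xi|}$. Since $0.99-\frac{\sqrt3}2>\frac1{10}$ and $e^{-K/10}=T^{-10}$, the same Cauchy estimates show that
\[
\mathcal E_K=(1-\chi_K)\No(u^K,u^K)\qquad\text{and}\qquad w_0=(1-\chi_K)u_0
\]
satisfy $\|\mathcal E_K\|_{L^2;\frac14,3}+\|w_0\|_{L^2;\frac14,3}\lesssim\epsilon T^{-10}$.

We look for $u=u^K+w$, where
\[
w(t)=e^{t\Co}w_0+\int_0^te^{(t-\tau)\Co}\big(\mathcal E_K+2\No(u^K,w)+\No(w,w)\big)\,d\tau .
\]
We work in $X^2$ with $E=L^2$, $r=\frac14$ and $\gamma=0$. Lemma \ref{lem:CK} applies because $e^{t\Co}$ is unitary and commutes with $D$. The terms that do not involve $w$ are $O(\epsilon T^{-9})$ in $X^2$. By \eqref{eq:product}, \eqref{def:rho}, \eqref{eq:uK} and the embedding $H^2\subset L^\infty$,
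\begin{align*}
\|\No(u^K,w)\|_{L^2;\rho,2}&\lesssim\epsilon L^3\,|\rho'|\,\|w\|_{L^2;\rho,3},\\
\|\No(w,w')\|_{L^2;\rho,2}&\lesssim LT\,|\rho'|\big(\|w\|_{L^2;\rho,2}\|w'\|_{L^2;\rho,3}+\|w\|_{L^2;\rho,3}\|w'\|_{L^2;\rho,2}\big).
\end{align*}
So there is a solution with $\|w\|_{X^2}\lesssim\epsilon T^{-9}$. Since $\rho\ge\frac18$, the bounds \eqref{eq:Eulerbound} follow from \eqref{eq:derivative}, \eqref{eq:uK} and the equation. Reality and parity are preserved by uniqueness.

Finally, take $g=e^{-T\Co}u^K(T)$. The first two bounds in \eqref{eq:g} have been proved. For the third, we use $\widehat{u_0}\in H^1\subset L^6$ and the divergence form of $\No$:
\[
\|\chi(|\nabla|/k)g\|_{L^2}\lesssim k\|\widehat{u_0}\|_{L^6}+k\int_0^T\|u^K\|_{L^\infty}\|u^K\|_{L^2}\,dt\lesssim k(\epsilon+\epsilon^2L^3).\qedhere
\]
\end{proof}

\section{\texorpdfstring{$X$}{X}-norm bounds}\label{sec:X}

In this section we prove \eqref{eq:expansion}. About the inviscid solution we use only \eqref{eq:Eulerbound} and $u_3|_{z=0}=0$.

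\subsection{The boundary layer}
Here $D_3=y\partial_y$. For functions of $x_h$ and of $(x_h,y)$ respectively, put
\[
|g|_*=\|g\|_{L^\infty(\R^2)}+T^{-1}\|g\|_{L^2(\R^2)},\qquad|g|_{E(t)}=\sup_{y>0}\frac{|g(\cdot,y)|_*}{G(t,y)}.
\]
By \eqref{eq:Eulerbound} and the trace theorem,
\begin{equation}\label{eq:slip}
\|\bar u(t)\|_{*;\frac1{16},s}\lesssim_s\frac{\epsilon L^2}{1+t},\qquad\|\dt\bar u(t)\|_{L^2(\R^2);\frac1{16},s}\lesssim_s\epsilon .
\end{equation}

\begin{proposition}\label{prop:layer}
The system \eqref{eq:Prandtl} has a solution on $[0,T]$ with
\begin{equation}\label{eq:layerbound}
\|v(t)\|_{E(t);\frac1{80},s}+\|F(t)\|_{E(t);\frac1{80},s}\lesssim_s\epsilon L^2 .
\end{equation}
Moreover, with $V=\int_0^\infty v\,dy$,
\begin{equation}\label{eq:flux}
\|\dt V\|_{L^2(\R^2);\frac1{80},s}\le C_{T,s}\,t^{-1/2},\qquad\|\partial_yv\|_{L^2(\R^2\times\R_+)}\le C_T\,t^{-1/4}.
\end{equation}
\end{proposition}

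\begin{proof}
Let $O(t)$ be the rotation of $\R^2$ by the angle $-t$. We solve
\begin{equation}\label{eq:Duhamel}
v(t)=-\int_0^th_1(t-\tau,y)\,O(t-\tau)\bar u(\tau)\,d\tau+\int_0^tO(t-\tau)H(t-\tau)F(\tau)\,d\tau
\end{equation}
in $X^1$, with $r=\frac1{20}$ and $\gamma=0$. By \eqref{eq:heatmajorant}, \eqref{eq:slip} and the definition of $G$, the first term is $O(\epsilon L^2)$ in $\|\cdot\|_{E(t);r,2}$, and hence in $X^1$. The second term satisfies \eqref{eq:majorant}, by \eqref{eq:heatmajorant} and the last bound in \eqref{eq:G}.

The operator $\mathcal M$ commutes with $D$, and
\[
|gg'|_{E(t)}\le\|g\|_{L^\infty}|g'|_{E(t)},\qquad\|\mathcal Mg\|_{L^\infty}\le\|g\|_{L^\infty}\lesssim\frac L{1+t}\,|g|_{E(t)}.
\]
Write $F=F_1(v)+F_2(v,v)$ with $F_1$ linear and $F_2$ bilinear. By \eqref{eq:derivative}, \eqref{eq:product} and \eqref{def:rho},
\begin{align*}
\|F_1(v)\|_{E;\rho,1}&\lesssim\epsilon L^3\,|\rho'|\,\|v\|_{E;\rho,2},\\
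\|F_2(v,v')\|_{E;\rho,1}&\lesssim L^2\,|\rho'|\big(\|v\|_{E;\rho,1}\|v'\|_{E;\rho,2}+\|v\|_{E;\rho,2}\|v'\|_{E;\rho,1}\big).
\end{align*}
Since $\epsilon L^4$ is small, Lemma \ref{lem:CK} gives a solution with $\|v\|_{X^1}\lesssim\epsilon L^2$. As $\rho\ge\frac1{40}$, \eqref{eq:layerbound} follows from \eqref{eq:derivative} and \eqref{eq:product}.

For \eqref{eq:flux}, let a tilde denote multiplication by $O(-t)$. We have $\int_0^\infty h_1(t,y)\,dy=(\pi t)^{-1/2}$ and $H(t)1=\operatorname{erf}(y/2\sqrt t)$, and the time derivative of the latter is $-h_1$. Integrating \eqref{eq:Duhamel} in $y$ and differentiating in $t$, we find
\[
\dt\widetilde V=-\frac{\bar u(0)}{\sqrt{\pi t}}-\int_0^t\frac{\partial_\tau\widetilde{\bar u}(\tau)}{\sqrt{\pi(t-\tau)}}\,d\tau+\int_0^\infty\widetilde F(t)\,dy-\int_0^t\!\int_0^\infty h_1(t-\tau,y)\widetilde F(\tau)\,dy\,d\tau .
\]
The first bound now follows from \eqref{eq:G}, \eqref{eq:slip} and \eqref{eq:layerbound}. For the second, integrate the first term of \eqref{eq:Duhamel} by parts in $\tau$. Then use $\|\partial_y\operatorname{erfc}(y/2\sqrt t)\|_{L^2_y}\lesssim t^{-1/4}$ and $\|\partial_yH(t)\|_{L^2\to L^2}\lesssim t^{-1/2}$.
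\end{proof}

\subsection{The approximate solution}
From now on $D_3=\phi\,\partial_z$ unless stated otherwise, and functions of $y$ are evaluated at $y=z/\sqrt\kap$. Put $\zeta=1-\phi^2$ and $W=\int_y^\infty\dv_hv\,dy'$, and define
\[
u^a=u+v^\kap+\sqrt\kap\,b,\qquad b=(\zeta'V,\ W-\zeta\dv_hV).
\]
Then $\dv u^a=0$ and $u^a(0)=u_0$. Since $\zeta(0)=1$ and $\zeta'(0)=0$, the field $u^a$ vanishes on the wall for $t>0$. Note also that
\begin{equation}\label{eq:b3}
\sqrt\kap\,b_3=-z\,\mathcal M\dv_hv+\sqrt\kap\,\phi^2\dv_hV .
\end{equation}
With $p$ the pressure of $u$, let
\[
\mathcal E=(\dt-\kap\Delta)u^a+u^a\cdot\nabla u^a+e_3\times u^a+\nabla p .
\]

\begin{lemma}\label{lem:approx}
There is an absolute constant $0<r_1\le\theta_0/2$ such that, for $\kap$ small in terms of $T$,
\[
\|u^a\|_{L^\infty;r_1,5}+\|(u^a)^\sharp\|_{L^\infty;r_1,5}\lesssim\frac{\epsilon L^3}{1+t},\qquad\|\mathcal E\|_{L^2;r_1,4}\le C_T\sqrt{\kap/t}.
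\]
\end{lemma}

\begin{proof}
By Cauchy's estimates, it suffices to bound the holomorphic extensions $g(x_h+a,\Psi_\theta(z))$ of these functions in $L^\infty(\HH)$ or $L^2(\HH)$, uniformly for complex $|a_1|,|a_2|,|\theta|\le2r_1$. By \eqref{def:flow},
\[
|\Psi_\theta(z)-z|\lesssim|\theta|\min\{z,1\},\qquad\Psi_\theta(z)=ze^{\theta'}\ \text{ with }|\theta'|\lesssim|\theta|.
\]
So for small $r_1$, Taylor's formula bounds the extension of $u$ pointwise by $\sum_\alpha16^{-|\alpha|}|\partial^\alpha u|/\alpha!$. It bounds the extension of $v$ by $\sum_\alpha80^{-|\alpha|}|D^\alpha v|/\alpha!$, with $D_3=y\partial_y$ in this sum. The same applies to derivatives of $u$, and to $D^\alpha v$, $F$, $\mathcal M\dv_hv$, $V$ and $W$; for the last one note that $y\partial_yW=-y\dv_hv$. Hence the sizes given by \eqref{eq:Eulerbound}, \eqref{eq:G}, \eqref{eq:layerbound} and \eqref{eq:flux} persist at the complex points. The same is true of $|\phi|\sim\min\{z,1\}$ and of the exponential decay of $\zeta$ and its derivatives. All bounds below are meant at these points.

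We have $|u|+|\nabla u|\lesssim\epsilon L^2/(1+t)$ and $|v|+|\mathcal M\dv_hv|\lesssim\epsilon L^3/(1+t)$. The field $b$ is bounded by $C_T$ in $L^2\cap L^\infty$, and so are $Db$ and $\Delta_hb$. For $z\le1$, we divide the third component of $u^a$ by $\phi$ using $u_3|_{z=0}=0$ and \eqref{eq:b3}. This gives
\[
|u^a|+|(u^a)^\sharp|\lesssim\frac{\epsilon L^3}{1+t}+C_T\sqrt\kap ,
\]
and the last term is absorbed when $\kap$ is small.

Using the equations for $u$ and $v$, together with \eqref{eq:b3}, we compute
\begin{align*}
\mathcal E={}&-\kap\Delta u-\kap\Delta_hv^\kap+\sqrt\kap\,\big((\dt-\kap\Delta)b+e_3\times b+(u^a)^\sharp\cdot Db+b\cdot\nabla u\big)+(\mathcal E',\ v\cdot\nabla_hu_3),\\
\mathcal E'={}&(u_h-\bar u+\sqrt\kap\,\zeta'V)\cdot\nabla_hv+v\cdot\nabla_h(u_h-\bar u)+\Big(\frac{u_3}z+\dv_h\bar u+\sqrt\kap\,\frac{\phi^2}z\dv_hV\Big)y\partial_yv .
\end{align*}
The functions $u_h-\bar u$, $\nabla_h(u_h-\bar u)$, $\nabla_hu_3$ and $u_3/z+\dv_h\bar u$ are $O(z)=O(\sqrt\kap\,y)$. They multiply functions whose $L^2(\R^2)$ norms are at most $C_Te^{-y}$. So the last term of $\mathcal E$ is at most $C_T\sqrt\kap$ in $L^2$. In $(\dt-\kap\Delta)b$ we use \eqref{eq:flux} and
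\[
(\dt-\kap\partial_z^2)W=\int_y^\infty\dv_h(F-v^\perp)\,dy' .
\]
The remaining terms are covered by the bounds already stated.
\end{proof}

\subsection{The remainder}

\begin{proof}[Proof of \eqref{eq:expansion}]
Assume $\kap T\le1$. We look for a solution $u^a+R$ of \eqref{eq:NSC}, where $R$ takes values in $L^2_\sigma(\HH)$ and solves
\begin{equation}\label{eq:R}
R(t)=-\int_0^tS(\kap(t-\tau))\big(\mathcal E+\mathcal LR+R^\sharp\cdot DR\big)\,d\tau,\qquad\mathcal LR=e_3\times R+(u^a)^\sharp\cdot DR+R^\sharp\cdot Du^a .
\end{equation}
We use $X^4$ with $E=L^2(\HH)$ and $r=r_1$, and with $\gamma$ to be chosen. We also use
\[
[R]=\sqrt\kap\,\sup_{0<t\le T}\|R(t)\|_{\dot H^1;\rho(t),3}.
\]
If $w(t)=\int_0^tS(\kap(t-\tau))g(\tau)\,d\tau$, then Lemmas \ref{lem:CK} and \ref{lem:Stokes} give
\begin{equation}\label{eq:Rlinear}
\|w\|_{X^4}\lesssim\int_0^Te^{-\gamma t}\|g\|_{L^2;\rho,4}\,dt,\qquad[w]\lesssim\sup_t\int_0^t\frac{\|g(\tau)\|_{L^2;\rho(\tau),3}}{\sqrt{t-\tau}}\,d\tau\lesssim\sup_\tau\sqrt\tau\,\|g\|_{L^2;\rho,3}.
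\end{equation}

\smallskip\noindent\textbf{1. Linear terms.}
By Lemma \ref{lem:approx} and Lemma \ref{lem:Hardy}, for $s=3,4$,
\[
\|\mathcal LR\|_{L^2;\rho,s}\lesssim\|R\|_{L^2;\rho,s}+\epsilon L^4\,|\rho'|\,\|R\|_{L^2;\rho,s+1}.
\]
So the contribution of $\mathcal LR$ to \eqref{eq:R} is $O(\gamma^{-1}+\epsilon L^4)\|R\|_{X^4}$ in $X^4$. We fix $\gamma$ large, so that this is at most $\frac14\|R\|_{X^4}$. The same contribution is at most $C_T\|R\|_{X^4}$ in $[\,\cdot\,]$. Hence there is $c_T>0$ such that the linear part of \eqref{eq:R} has norm at most $\frac12$ for
\[
\|R\|=\|R\|_{X^4}+c_T[R].
\]

\smallskip\noindent\textbf{2. The quadratic term.}
The inequality $\|g\|_{L^\infty}^2\lesssim\|g\|_{L^2_zH^2_h}\|\partial_zg\|_{L^2_zH^2_h}$ gives
\begin{equation}\label{eq:Linfty}
\|R(t)\|_{L^\infty;\rho,1}\lesssim\kap^{-1/4}\big(\|R(t)\|_{L^2;\rho,3}+[R]\big)\le C_T\kap^{-1/4}\|R\|.
\end{equation}
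By \eqref{eq:product} and Lemma \ref{lem:Hardy}, for $s=3,4$,
\[
\|R^\sharp\cdot DR'\|_{L^2;\rho,s}\lesssim\|R\|_{L^2;\rho,s+1}\|R'\|_{L^\infty;\rho,1}+\|R\|_{L^\infty;\rho,1}\|R'\|_{L^2;\rho,s+1}.
\]
Since $|\rho'|^{-1}\le C_T$, \eqref{eq:Rlinear} shows that the bilinear part of \eqref{eq:R} has norm at most $C_T\kap^{-1/4}$.

\smallskip\noindent\textbf{3. Conclusion.}
By Lemma \ref{lem:approx} and \eqref{eq:Rlinear}, the contribution of $\mathcal E$ has norm at most $C_T\sqrt\kap$. So for $\kap$ small in terms of $T$, \eqref{eq:R} has a solution with $\|R\|\le C_T\sqrt\kap$. By \eqref{eq:Linfty}, $\|R\|_{L^\infty}\le C_T\kap^{1/4}$.

Using \eqref{eq:flux}, we see that $u^a+R$ is a weak solution of \eqref{eq:NSC} in
\[
C([0,T];L^2_\sigma)\cap L^2(0,T;H^1_0)\cap L^\infty([0,T]\times\HH).
\]
A bounded weak solution in the energy class satisfies the energy equality and coincides with every Leray--Hopf solution that has the same datum; see \cite[Chapter V]{Sohr}. The Coriolis term is skew-symmetric and drops out of those proofs. Thus $u^\kap=u^a+R$ on $[0,T]$, and $u^\kap-u-v^\kap=\sqrt\kap\,b+R$ satisfies \eqref{eq:expansion}.
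\end{proof}

\section{Late times}\label{sec:late}

\begin{proof}[Proof of \eqref{eq:late}]
Let $\beta=T^{-c_2}$, where $0<c_2<\frac1{10}$ is an absolute constant to be chosen. For large $T$ we have $K\le\beta^{-1/5}$. In this proof $C$ denotes absolute constants that do not depend on $c_2$.

\smallskip\noindent\textbf{1. Removing the degenerate frequencies.}
Let $g$ be as in \eqref{eq:g}, and put $\widehat{g_1}=(1-\chi(|\xi|/\beta^{1/10}))\widehat g$. Then $\|g-g_1\|_{L^2}\lesssim\beta^{1/10}$ and $\|\widehat{g_1}\|_{H^1}\lesssim\beta^{-1/10}$. Let $\widehat{g_2}$ be the convolution of $\widehat{g_1}$ with a radial mollifier at scale $\beta$. Then
\[
\|g_1-g_2\|_{L^2}\lesssim\beta^{9/10},\qquad\|\widehat{g_2}\|_{L^6}\lesssim\beta^{-1/10},\qquad\|\widehat{g_2}\|_{C^4}\lesssim\beta^{-C}.
\]
Define $g_3$ by
\[
\widehat{g_3}=\big(1-\chi(|\xi_3|/\beta)\big)\big(1-\chi(|\xi_h|/\beta)\big)\,\widehat{\mathbb Pg_2}.
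\]
The two cutoffs act on a subset of the support of measure $O(\beta K^2)$. By H\"older's inequality they cost $O((\beta K^2)^{1/3}\beta^{-1/10})$ in $L^2$. So $g_3$ is real and divergence-free, and $\|u_+-g_3\|_{L^2}\lesssim\beta^{1/10}$.

For $t\ge T$ let $w(t)=e^{t\Co+\kap(t-T)\Delta}g_3$. Since $\|\Delta u_+\|_{L^2}\lesssim1$,
\begin{equation}\label{eq:wclose}
\|w(t)-e^{t(\Co+\kap\Delta)}u_+\|_{L^2}\lesssim\beta^{1/10}+\kap T .
\end{equation}

\smallskip\noindent\textbf{2. Cutting off at the wall.}
Let $\vartheta(z)$ be smooth, equal to $0$ for $z\le\frac12$ and to $1$ for $z\ge1$. Put
\[
\widetilde w=\curl\big(\vartheta\,(-\Delta)^{-1}\curl w\big).
\]
This field is divergence-free, vanishes near the wall, and equals $w$ for $z\ge1$. The derivatives of order $\alpha$ of $e^{-\kap(t-T)|\xi|^2}$ are $O(|\xi|^{-|\alpha|})$, uniformly in $\kap$ and $t$. Hence Lemma \ref{lem:waves} applies to $w$, to its vector potential, and to their space and time derivatives. It gives
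\[
\|\nabla\widetilde w\|_{L^\infty}\lesssim\beta^{-C}t^{-3/2},\qquad\|\widetilde w-w\|_{H^2(\HH)}+\|\dt(\widetilde w-w)\|_{L^2(\HH)}\lesssim\beta^{-C}t^{-2}.
\]
The field $w$ solves the linearized equation, with some pressure $q$. Therefore
\[
\widetilde{\mathcal E}=(\dt-\kap\Delta)\widetilde w+\widetilde w\cdot\nabla\widetilde w+e_3\times\widetilde w+\nabla q
\qquad\text{satisfies}\qquad
\|\widetilde{\mathcal E}\|_{L^2(\HH)}\lesssim\beta^{-C}t^{-3/2}.
\]
We now choose $c_2$ so that $\beta^{-C}\le T^{1/4}$ for all of these constants $C$.

\smallskip\noindent\textbf{3. Relative energy.}
The solution $u^\kap$ satisfies the energy equality on $[0,T]$, and hence the energy inequality starting from time $T$. Testing its equation with $\widetilde w$ gives, for $d=u^\kap-\widetilde w$ and $t\ge T$,
\[
\tfrac12\|d(t)\|_{L^2}^2\le\tfrac12\|d(T)\|_{L^2}^2+\int_T^t\big(\|\nabla\widetilde w\|_{L^\infty}\|d\|_{L^2}^2+\|\widetilde{\mathcal E}\|_{L^2}\|d\|_{L^2}\big)\,d\tau .
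\]
The integrals of $\|\nabla\widetilde w\|_{L^\infty}$ and $\|\widetilde{\mathcal E}\|_{L^2}$ over $[T,\infty)$ are $O(T^{-1/4})$. We bound $d(T)$ by means of \eqref{eq:expansion} and Step 1. Gronwall's inequality then yields
\[
\sup_{t\ge T}\|u^\kap(t)-w(t)\|_{L^2(\HH)}\lesssim C_T\kap^{1/4}+\beta^{1/10}+T^{-1/4}.
\]
Together with \eqref{eq:wclose}, this proves \eqref{eq:late} with $c_1=c_2/20$, once $T$ is large and $\kap$ is small in terms of $T$. The proof of Theorem \ref{thm:precise} is complete.
\end{proof}

\begin{remark}
Step 3 also applies on $\R^3$ with $\kap=0$ and without the cutoff. So if $u$ extends to a global smooth solution, as it does under the hypotheses of \cite{RT}, then $\|u(t)-e^{t\Co}u_+\|_{L^2}\le T^{-c_1}$ for $t\ge T$. In that case Theorem \ref{thm:precise} gives
\[
\limsup_{\kap\to0}\ \sup_{t\ge0}\ \|u^\kap(t)-e^{\kap t\Delta}u(t)\|_{L^2(\HH)}\le2\exp(-c\epsilon^{-1/5}).
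\]
\end{remark}

\appendix
\section{Additional lemmas}

\subsection{A conormal Hardy inequality}

\begin{lemma}\label{lem:Hardy}
Let $D_3=\phi\,\partial_z$, let $R\in L^2_\sigma(\HH)$, and let $E$ be $L^2(\HH)$ or $L^\infty(\HH)$. For $r_1/2\le r\le r_1$,
\[
\|R^\sharp\|_{E;r,s}\lesssim_s\|R\|_{E;r,s+1}.
\]
\end{lemma}

\begin{proof}
We have $R_3=-\int_0^z\dv_hR_h\,dz'$ and $1/\phi=1+1/(e^z-1)$. Thus
\[
\frac{R_3}\phi=R_3-\mathcal A(e^{-z}\dv_hR_h),\qquad\mathcal Ag=\frac1{e^z-1}\int_0^ze^{z'}g\,dz'=\int_{-\infty}^0e^\theta\,g(x_h,\Psi_\theta(z))\,d\theta .
\]
The last formula shows that $\mathcal A$ commutes with $D$ and is bounded on $L^\infty$. It is also bounded on $L^2$, since $J_\theta\ge e^\theta$ for $\theta\le0$. By \eqref{def:flow} and Cauchy's estimates, $\|e^{-z}\|_{L^\infty;r,s}\lesssim_s1$. The lemma now follows from \eqref{eq:derivative} and \eqref{eq:product}.
\end{proof}

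\subsection{Nondegenerate waves}

\begin{lemma}\label{lem:waves}
Let $0<\beta\le\frac12$. Let $a$ be supported in $\{|\xi|\le\beta^{-1},\ |\xi_h|\ge\beta,\ |\xi_3|\ge\beta\}$ with $\|a\|_{C^4}\le1$, and put $I(t,x)=\int e^{i(x\cdot\xi\pm t\Lambda)}a\,d\xi$. There is an absolute constant $C$ such that for $t\ge2\beta^{-5}$,
\[
\|I(t)\|_{L^\infty(\R^3)}\lesssim\beta^{-C}t^{-3/2},\qquad\sup_{|z|\le1}\|I(t,\cdot,z)\|_{L^2\cap L^\infty(\R^2)}\lesssim\beta^{-C}t^{-2}.
\]
\end{lemma}

\begin{proof}
Near the support, each derivative of $\Lambda$ is bounded by a power of $\beta^{-1}$. So is the inverse of the Hessian, since $\det\nabla^2\Lambda=\xi_3|\xi_h|^2/|\xi|^9$. By a partition of unity with $O(\beta^{-C})$ elements, we may assume that $a$ is supported in a ball on which $|\nabla\Lambda(\xi)-\nabla\Lambda(\xi')|\gtrsim\beta^C|\xi-\xi'|$.

Put $N=t^{-1/2}(x\pm t\nabla\Lambda)$. The operator $(1+|N|^2)^{-1}(1-it^{-1/2}N\cdot\nabla_\xi)$ fixes the exponential, and the derivatives of $N$ with respect to $t^{1/2}\xi$ are $O(\beta^{-C})$. Four integrations by parts give
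\[
|I|\lesssim\beta^{-C}\int_{\operatorname{supp}a}(1+|N|)^{-4}\,d\xi\lesssim\beta^{-C}t^{-3/2}.
\]

For $|z|\le1$ we have $|z\pm t\partial_{\xi_3}\Lambda|\ge t\beta^5/2$ on the support, because $\partial_{\xi_3}\Lambda=|\xi_h|^2/|\xi|^3$. Two integrations by parts in $\xi_3$ bound the horizontal Fourier transform of $I$ by $O(\beta^{-C}t^{-2})$. This transform is supported in $\{|\xi_h|\le\beta^{-1}\}$, which gives the second estimate.
\end{proof}

\end{document}
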